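\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\A}{\mathcal A}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sK}{\mathsf K}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}
\title{First-order sentences in small cancellation and random quotients of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that each first-order sentence has the same truth value in a non-elementary torsion-free hyperbolic group and in all of its sufficiently strong small cancellation quotients. In particular, Knight's conjecture on random groups holds over every such group, for sentences with any number of quantifiers.
\end{abstract}

\section{Introduction}
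By the solution of Tarski's problem \cite{S6}, \cite{KM}, all non-abelian free groups have one first-order theory. Knight conjectured that this is also the almost sure theory of few-relator random groups. After the partial results \cite{KS1}, \cite{KS2}, \cite{M1}, \cite{M2}, Kharlampovich, Miasnikov and Sklinos \cite{KMS} established it for random quotients of a free group at every density $d<1/2$. Less is known when the free group is replaced by a torsion-free hyperbolic group. There Coulon, Fournier-Facio and Ho \cite{CFH} treated one-quantifier formulas, for few-relator random quotients and, more generally, for sufficiently strong small cancellation quotients.

We remove the restriction on quantifiers. The condition $C'(\lambda)$, which excludes proper powers, is stated in Definition \ref{sc}. We write $\bar\Gamma=\Gamma/\langle\!\langle R\rangle\!\rangle$.

\begin{theorem}\label{main}
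Let $\Gamma$ be a non-elementary torsion-free hyperbolic group with a fixed Cayley graph, and let $\sigma$ be a first-order sentence with constants in $\Gamma$. There is $\lambda>0$ such that, for every finite or infinite set $R\subset\Gamma$ satisfying $C'(\lambda)$, the sentence $\sigma$ is true in $\bar\Gamma$ if and only if it is true in $\Gamma$.
\end{theorem}

\begin{theorem}\label{random}
For every formula $\varphi(x)$ there is $d_0>0$ with the following property. Let $\Gamma$ be as above and let $a$ be a tuple in $\Gamma$. Let $R$ consist of at most $|B_\ell|^{d_0}$ independent uniformly distributed elements of the ball $B_\ell$, or of the sphere, of radius $\ell$. Then, outside an event whose probability is exponentially small in $\ell$,
$$\bar\Gamma\models\varphi(\bar a)\iff\Gamma\models\varphi(a).$$
In particular, if the number of relators is bounded or subexponential, the almost sure theory of $\bar\Gamma$ is the theory of $\Gamma$.
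\end{theorem}

Compared with \cite{KMS}, the base group need not be free and the relators need not be random. To our knowledge Theorem \ref{main} is new for free groups as well. The constant $\lambda$ must depend on $\sigma$: if $w$ is a small cancellation word, then $\forall x,y\,(w(x,y)=1\to[x,y]=1)$ holds in $F_2$ and fails in $\langle a,b\mid w\rangle$. Our $d_0$ also depends on the formula. Thus we do not recover the whole range $d<1/2$ of \cite{KMS}, and we leave that range open for general $\Gamma$.

Both results come from the next two theorems, in which the group need not be hyperbolic. Let $F_\omega$ be free of countably infinite rank.

\begin{theorem}\label{stable}
For every formula $\varphi(x)$ there is $\lambda>0$ with the following property. Let $\Gamma$ be any group without elements of order two acting on a hyperbolic space with base point $o$, and let $R\subset\Gamma$ satisfy $C'(\lambda)$. Let $a$ be a tuple whose entries move $o$ by at most $\lambda\|r\|$ for all $r\in R$. Then $\Gamma*F_\omega\models\varphi(a)$ if and only if $\bar\Gamma*F_\omega\models\varphi(\bar a)$.
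\end{theorem}

\begin{theorem}\label{ah}
Let $G$ be an acylindrically hyperbolic group with no element of order two and no non-trivial finite normal subgroup. Then $G$ is an elementary subgroup of $G*F$ for every free group $F$.
\end{theorem}

For torsion-free hyperbolic groups Theorem \ref{ah} is due to Sela \cite{S7}. Andr\'e and Fruchter \cite{AF} proved that the embedding is $\exists\forall\exists$-elementary, and asked whether it is elementary.

We use neither quantifier elimination nor the shortening argument, so Theorem \ref{ah} also reproves the elementary equivalence of free groups. The idea is to write elements in a normal form over a large alphabet, and to show that all but boundedly many letters can be replaced by free generators without affecting a given formula (Theorem \ref{core}). The main input is Jaikin-Zapirain's theorem on $L^2$-closures in free groups \cite{JZ}. It takes the place of the bounds on the number of rigid solutions in \cite{S3}, \cite{KM}. Replacing marked letters by variables goes back to Merzlyakov \cite{Mer}, and representatives that form tripods up to a bounded error go back to Rips and Sela \cite{RS}. Our normal forms are built from the standard paths of \cite{BBFS}.

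\section{Preliminary results}
\begin{definition}\label{sc}
Let $\Gamma$ act by isometries on a $\delta$-hyperbolic geodesic space, $\delta>0$, and let $R\subset\Gamma$. For $r\in R$ put $\|r\|=\inf_p d(p,rp)$, choose $p$ with $d(p,rp)\le\|r\|+\delta$, and let $Y_r=\bigcup_n r^n[p,rp]$. The set $R$ satisfies $C'(\lambda)$ if for all $r,r'\in R$ and $g\in\Gamma$ we have $\delta\le\lambda\|r\|$, and the nearest point projection of $gY_{r'}$ to $Y_r$ has diameter at most $\lambda\|r\|$ unless $r'=r$ and $g\in\langle r\rangle$.
\end{definition}
In a Cayley graph we take $\delta\ge1$ and choose $p$ to be a vertex.

For a tuple $x$ in a group $G$ we write $G\Vdash\varphi(x)$ if $G*F_\omega\models\varphi(x)$. The Tarski--Vaught test, applied using permutations of a basis, shows that $G*F_\omega$ is elementary in $G*F_\omega*F(S)$. So the relation $\Vdash$ is unchanged when $G$ is replaced by $G*F(S)$. Moreover, $G\Vdash\exists y\,\psi(x,y)$ if and only if $G*F(S)\Vdash\psi(x,y)$ for some $S$ and some $y\in G*F(S)$. In inductions on formulas, the only atomic formula will be $x_1x_2=x_3$.

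Let $F=F(\A)$ be a free group. For $H\le F$ let $\Sigma_H$ be the Schreier graph, with vertices $Hg$ and base vertex $H$. The \emph{core} of $H$ is the union of the reduced loops at the base vertex. Cutting it at the base vertex and at the vertices of valence at least three gives its \emph{arcs}. Let $H\le K$, and let $P$ be a finite set of vertices, or of edges, of $\Sigma_H$. The \emph{loss} of $P$ in $K$ is $|P|$ minus the size of its image in $\Sigma_K$.

Embed $\mathbb QF$ in a division ring $\mathcal D$ of Malcev--Neumann series. Let $\partial g\in\mathcal D^{(\A)}$ be the vector of Fox derivatives of $g$, so that $\partial(gh)=\partial g+g\,\partial h$. Let $L_H$ be the left $\mathcal D$-span of $\partial H$, and let $\beta(H)=\dim L_H$. Then $\beta(H)\le\rk H$ and $L_{\langle H,K\rangle}=L_H+L_K$.

\begin{theorem}[Jaikin-Zapirain]\label{jz}
If $H\le F$ is finitely generated, then the subgroup $\tilde H=\{g\in F:\partial g\in L_H\}$ has rank $\beta(H)$.
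\end{theorem}
This is \cite[Theorem 1.1, Corollaries 1.2 and 1.5]{JZ}: the subgroup $\tilde H$ is the $L^2$-closure of $H$, it has the least rank among subgroups containing $H$, and it is $L^2$-independent. The division ring used there is the universal one, which embeds in $\mathcal D$ by \cite{Lew}. We call $H$ \emph{closed} if $H=\tilde H$.

\begin{lemma}\label{forest}
Let $C$ be closed, and let $K_1,\dots,K_n\ge C$ be finitely generated subgroups such that the subspaces $L_{K_i}/L_C$ are linearly independent. Let $P$ be a non-empty finite set of vertices, or of edges, of $\Sigma_C$. Then the sum of the losses of $P$ in $K_1,\dots,K_n$ is less than $|P|$.
\end{lemma}
\begin{proof}
An edge is determined by its label and its origin, so it is enough to consider vertices. We may replace each $K_i$ by its closure. Let $P_i$ be the image of $P$ in $\Sigma_{K_i}$. Form the bipartite graph on $P\sqcup\bigsqcup_iP_i$ in which each point of $P$ is joined to its $n$ images. If this graph is a forest, then $n|P|<|P|+\sum|P_i|$, which is the assertion.

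Suppose that it has an embedded cycle, passing in order through $Cg_1,\dots,Cg_m\in P$. Put $g_{m+1}=g_1$, and let $K_{i_s}g_s=K_{i_s}g_{s+1}\in P_{i_s}$ be the intermediate vertices. Then $k_s=g_sg_{s+1}^{-1}$ lies in $K_{i_s}\setminus C$ and $k_1\cdots k_m=1$. Hence $\sum_s g_1g_s^{-1}\partial k_s=0$, and independence gives
\begin{equation}\label{fox}
\sum_{s:\,i_s=i_1}g_1g_s^{-1}\,\partial k_s\in L_C.
\end{equation}
Let $K=K_{i_1}$. As the cycle is embedded, $g_1g_s^{-1}\notin K$ for each $s\ne1$ in this sum. By Theorem \ref{jz}, the derivatives of a basis of $K$ form a basis of $L_K$. In that basis every $\partial k$, $k\in K$, has coordinates in $\mathbb QK$. The map $\mathcal D\to\mathcal D$ which keeps only the terms of a series that lie in $K$ is right $\mathbb QK$-linear. Applied to coordinates, it therefore preserves $L_C$, and it sends the sum (\ref{fox}) to $\partial k_1$. So $k_1\in\tilde C=C$, a contradiction.
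\end{proof}

\section{Replacing letters by free generators}\label{sec:core}
\subsection{Normal forms and charts}
\begin{definition}
Let $\kappa\ge2$. A \emph{$\kappa$-normal form} on a group $G$ is an epimorphism $F(\A)\to G$ together with a set of reduced words, called \emph{legal}, such that:
\begin{enumerate}
\item[(N1)] Every element of $G$ has exactly one legal representative. Letters are legal, and so are inverses and subwords of legal words.
\item[(N2)] A word is legal if all its subwords of length at most $\kappa$ are legal.
\item[(N3)] If $u,v$ are legal and $w$ is the legal form of $uv$, one can write, without cancellation, $u=pc_1q^{-1}$, $v=qc_2p'$, $w=pc_3p'$ with $|c_i|\le\kappa$.
\end{enumerate}
\end{definition}
The group $G*F(S)$ inherits a $\kappa$-normal form over $\A\sqcup S$: a reduced word is legal if its maximal subwords over $\A$ are legal.

A \emph{chart} of $G$ is a pair $\sK=(K,Z_K)$ with $Z_K\subseteq\A$ and $F(Z_K)\le K\le F(\A)$. Charts are ordered by inclusion of both entries. The chart \emph{contains} a set $E$ of words if $E\subseteq K$ and $E\cap\A\subseteq Z_K$. Put
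$$G[\sK]=G*_{F(Z_K)}K,$$
the pushout. Words in $K$ represent elements of $G[\sK]$, and there is a natural retraction $G[\sK]\to G$. The loops at the base of $\Sigma_K$ labelled by $Z_K$ are called \emph{ground loops}. Let $E_K$ be the set of all other edges. Reading loops in $\Sigma_K$ embeds $G[\sK]$ in $G*F(E_K)$ as a free factor with a free complement.

\begin{theorem}\label{core}
For every formula $\varphi(x)$ and every $\kappa$ there is $N$ with the following property. Let $G$ have a $\kappa$-normal form and let $x$ be a tuple of legal words. Then there is a set $E$ of at most $N$ legal words, including the entries of $x$, such that for every chart $\sK$ containing $E$,
$$G[\sK]\Vdash\varphi(x)\iff G\Vdash\varphi(x).$$
\end{theorem}

The applications use only the following special case. For $T\subseteq\A$, let $\mu_T:G\to G*F(T)$ be the map which writes an element in legal form and then regards the letters of $T$ as new free generators. Taking $\sK=(F(\A),\A\setminus T)$ gives
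\begin{equation}\label{replace}
G\Vdash\varphi(x)\iff G*F(T)\Vdash\varphi(\mu_Tx)\qquad\text{whenever }T\cap E=\emptyset.
\end{equation}

The rest of this section proves Theorem \ref{core} by induction on $\varphi$. If $x_1x_2=x_3$ fails in $G$, it fails in every $G[\sK]$. If it holds, put in $E$ the $x_i$, the words $p,q,p'$ of (N3), and the letters of the $c_i$. Boolean connectives are immediate. So let $\varphi=\exists y\,\psi(x,y)$, and suppose that the theorem holds for $\psi$ and fails for $\varphi$.

\subsection{Generic charts and small charts}
Choose a counterexample for each $N$, all lying in a large limit stage $V_\alpha$ of the set-theoretic hierarchy. Let $\mathfrak M$ be a non-principal ultrapower of $(V_\alpha,\in)$ over $\mathbb N$. The counterexamples define in $\mathfrak M$ a group $G$ with a $\kappa$-normal form and a tuple $x$. \emph{Until the end of this section, groups, words, graphs and finite sets are understood in the sense of $\mathfrak M$.} In particular, subgroups are closed under products of non-standard length. By \L o\'s's theorem, the results of Section 2 and the induction hypothesis hold in $\mathfrak M$. \emph{Bounded} means less than a standard integer.

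Fix a countable elementary substructure of $\mathfrak M$ containing $G$, its normal form and $x$, and call its elements \emph{old}. Elements and subsets of an old set of bounded size are old. An \emph{old letter} always means an old element of $\A$.

A chart of $G$ is \emph{generic} if it contains all old legal words. The chart $(F(\A),\A)$ is generic, and its group is $G$. By the choice of the counterexamples and countable saturation, there is also a generic chart in whose group $\varphi(x)$ has the opposite truth value. We obtain a contradiction by proving the following.

\begin{prop}\label{generic}
If $\sK,\sK'$ are generic and $G[\sK]\Vdash\varphi(x)$, then $G[\sK']\Vdash\varphi(x)$.
\end{prop}

A \emph{defect} is a reduced path of length at most $\kappa$ with an illegal label. A word is \emph{tame} if it is a product of boundedly many legal words; equivalently, its reduced form has boundedly many defects. A chart $\sD=(D,Z_D)$ is \emph{small} if $Z_D$ is bounded and $D$ is generated by boundedly many tame words. The second condition says that the core of $D$ has boundedly many arcs, all with tame labels. Such a core has bounded valences and boundedly many defects, and each of its vertices is joined to the base by a tame path. These notions, and the next lemma, also apply to the groups $G*F(S)$.

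\begin{lemma}\label{normalize}
Let $\sD$ be small and $m$ bounded. There is a small chart $\sD^+\supseteq\sD$ such that, whenever $u\in D$ is a product of $m$ legal words, the legal form of $u$ lies in $D^+$ and equals $u$ in $G[\sD^+]$.
\end{lemma}
\begin{proof}
By induction it suffices, for $m\ge2$, to find a small $\sD'\supseteq\sD$ such that each such $u$ equals, in $G[\sD']$, an element of $D'$ that is a product of $m-1$ legal words. Write $u=u_1\cdots u_m$ without cancellation, with $u_i$ legal. We may assume that $u_1u_2$ is illegal. By (N3), $u_1u_2=pc_1c_2p'$ has legal form $pc_3p'$.

In the core of $D$, the subpath $c_1c_2$ of $u$ meets a defect. So there are only boundedly many possibilities for this path, and hence for $c_3$, which is the legal form of $c_1c_2$. For each possibility, adjoin the letters of $c_1,c_2,c_3$ to both entries of the chart, and adjoin to $D$ a tame word leading from the base to the origin of the path. In the resulting chart $p\in D'$, and $u$ equals $pc_3p'u_3\cdots u_m$ in $G[\sD']$.
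\end{proof}

Let $H=G*F(S)$, and let $\rho:F(\A\sqcup S)\to F(\A)$ delete the letters of $S$. Let $\sD$ be a small chart of $H$. An old small chart $\sC=(C,Z_C)$ of $G$ is \emph{transverse} to $\sD$ if:
\begin{itemize}
\item $Z_C$ contains the old letters of $Z_D$;
\item every non-empty old set $P$ of vertices, or of edges, of the core of $C$ has loss less than $|P|/n$ in $\langle C,\rho D\rangle$, for every standard $n$.
\end{itemize}
It is then transverse to every small chart contained in $\sD$.

\begin{lemma}\label{transverse}
Every old small chart $\sC_0$ is contained in one that is transverse to $\sD$.
\end{lemma}
\begin{proof}
First adjoin the old letters of $Z_D$ to $\sC_0$. Among old subgroups $C'\ge C_0$ of bounded rank, choose one minimizing the standard integer
$$b=\beta(\langle C',\rho D\rangle)-\beta(C').$$
Enlarging $C'$ cannot increase this difference. So it equals $b$ for every larger old subgroup of bounded rank, and by Theorem \ref{jz} we may take $C'$ closed.

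Suppose that a non-empty old set $P$ in the core of $C'$ has loss at least $|P|/n$ in $\langle C',\rho D\rangle$, with $n$ standard. We choose successively old subgroups $D_1,\dots,D_n$, of rank at most $\rk D$, such that $P$ has loss at least $|P|/n$ in $K_i=\langle C',D_i\rangle$ and
$$\beta(K_i)-\beta(C')=b=\beta(\langle C',D_1,\dots,D_i\rangle)-\beta(\langle C',D_1,\dots,D_{i-1}\rangle).$$
This is possible by elementarity: at each step the conditions on $D_i$ have old parameters, and $\rho D$ satisfies them. The subspaces $L_{K_i}/L_{C'}$ are then independent, contradicting Lemma \ref{forest}.

Finally, let $C\le C'$ be the subgroup whose core is the image of the core of $C_0$ in that of $C'$. It is old and of bounded rank, and its arcs are labelled by subwords of tame generators of $C_0$. Losses in $\langle C,\rho D\rangle$ do not exceed those in $\langle C',\rho D\rangle$. So $(C,Z_{C_0})$ is as required.
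\end{proof}

\subsection{Splitting off an old chart}
Fix a generic chart $\sK$, and suppose that $S$ contains a separate letter $s_e$ for each $e\in E_K$. Given $g\in F(\A)$, follow its path from the base of $\Sigma_K$, and read $as_e$ instead of $a$ along each edge $e\in E_K$ with label $a$. Call the resulting word $\iota(g)$. Then $\iota$ preserves legality, $\rho\iota$ is the identity, and $\iota$ is a homomorphism on $K$. The embedding of $G[\sK]$ in $G*F(E_K)$ shows that
\begin{equation}\label{insert}
G[\sK]\Vdash\varphi(x)\iff H\Vdash\varphi(\iota x).
\end{equation}

Every old small chart $\sC$ is contained in $\sK$. An old edge of the core of $C$ has an old label, and its origin is reached by an old tame word. It therefore maps to a ground loop of $\sK$, so \emph{$\iota$ inserts nothing at old edges}. All edges of this core within bounded distance of the base or of a defect are old.

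We also regard $\sC$ as a chart of $H$. For a small chart $\sD$ of $H$ put
$$\sJ=\iota\sC\vee\sD=(\langle\iota C,D\rangle,\ Z_C\cup Z_D).$$
This is a small chart, and $\iota$ induces a homomorphism $H[\sC]\to H[\sJ]$ which is the identity on $H$. Let $Z_D^*$ be the set of letters in $Z_D$ other than old letters.

\begin{lemma}\label{split}
Suppose that $\sC$ is transverse to $\sD$.
\begin{enumerate}
\item There is a free decomposition $J=\iota C*F(Z_D^*)*B$. Consequently $H[\sJ]=H[\sC]*B$.
\item One can choose $B$ and a bounded $m$ so that every legal $y\in J$ is a product $f_1\cdots f_l$ of elements of $\langle\iota C,Z_D^*\rangle\cup B$ in which each $f_i\cdots f_j$ is a product of $m$ legal words.
\item If a legal word $u\in J$ represents an element $h$ of the factor $H[\sC]$, then $h$ is represented in $H[\sC]$ by a legal word in $\langle C,Z_D^*\rangle=C*F(Z_D^*)$. Here the letters of $Z_D^*$ are evaluated in $H$.
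\end{enumerate}
\end{lemma}
\begin{proof}
The rule $Cg\mapsto J\iota(g)$ defines a map $f$ from the core of $C$ to the core of $J$, which takes reduced paths to reduced paths. The image of an edge $e$ consists of an edge $e'$ with the same label, and possibly an edge labelled in $S$. Composing $f$ with $Jw\mapsto\rho(J)\rho(w)$ gives the natural map to the Schreier graph of $\langle C,\rho D\rangle$. So $f$ is injective on old vertices, and $e\mapsto e'$ has infinitesimal relative loss on each old set of edges.

1. Let $\Delta$ be the core of $C$ with a loop attached at the base for each letter of $Z_D^*$. It is folded, because the other labels at the base are old. Extend $f$ to these loops. List the arcs $a_1,\dots,a_n$ of $\Delta$, first the new loops and then the others in order of increasing length.

We claim that each $f(a_i)$ crosses exactly once some edge $e_i$ which is not crossed by any $f(a_j)$, $j<i$. This is clear for the new loops. For another arc, the edges of the core of $C$ in $a_1,\dots,a_i$ form an old set $P$ of size at most $n|a_i|$. So all but an infinitesimal proportion of the edges of $a_i$ share their image with no other edge of $P$. If $|a_i|$ is unbounded, we can choose one whose image is not a loop coming from $Z_D^*$. If $|a_i|$ is bounded, any edge will do, since its label is old. This proves the claim.

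Modify the core of $J$ by deleting $e_1,\dots,e_n$ and adding edges $\alpha_i$ with the same endpoints as $f(a_i)$. Call the new graph $\Theta$. Orient $e_i$ so that $f(a_i)=u_ie_iv_i$. The paths $u_i,v_i$ involve $e_j$ only for $j<i$. Hence $\alpha_i\mapsto f(a_i)$ is an isomorphism of fundamental groupoids, whose inverse is given by the successive substitutions
\begin{equation}\label{subst}
e_i\mapsto u_i^{-1}\alpha_iv_i^{-1},\qquad i=n,\dots,1.
\end{equation}
Endpoints of arcs are old, so the $\alpha_i$ form a copy of $\Delta$ in $\Theta$. Choose a maximal tree in this copy. Let $B$ be the fundamental group of the union of this tree with the edges of $\Theta$ outside the copy. This gives the decomposition.

2. Apply (\ref{subst}) to the path $y$, without reducing. After $j$ substitutions, each initial segment of the path represents a prefix of $y$ multiplied by at most $j$ subwords of the labels of the $f(a_i)^{\pm1}$. These labels are tame and $n$ is bounded. Now cut the final path at both ends of every $\alpha$-edge, and join the cut points to the base through the tree. This gives the factors $f_i$. Each $f_1\cdots f_j$ is a product of a uniformly bounded number of legal words, and so is each $f_i\cdots f_j$.

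3. Write $h=g_0\gamma_1g_1\cdots\gamma_lg_l$. Here the $\gamma_i$ are non-trivial reduced loops in the core of $C$ which avoid ground loops, and the $g_i$ are legal words for elements of $H$, non-empty for $0<i<l$. In $H*F(E_J)$ this element becomes
\begin{equation}\label{word}
g_0f(\gamma_1)g_1\cdots f(\gamma_l)g_l,
\end{equation}
where ground loops of $\sJ$ are read as letters of $H$.

An old edge of $\gamma_i$ does not map to a ground loop. Otherwise its origin would be the base, by injectivity on old vertices, and its label would lie in $Z_C$. It follows that a run of ground loops inside $f(\gamma_i)$ is not adjacent to any $g_j$. It also contains no image of a defect, so it is legal. Thus (\ref{word}) is legal in $H*F(E_J)$. So is the path $u$, and by (N1) the two coincide.

Hence the $g_i$ are words over $Z_C\cup Z_D^*$, and $u$ is the word $g_0\iota(\gamma_1)g_1\cdots\iota(\gamma_l)g_l$. An illegal subword of length at most $\kappa$ in $g_0\gamma_1g_1\cdots\gamma_lg_l$ could involve only old edges of the $\gamma_i$. It would therefore occur in $u$, which is impossible. By (N2), this word is legal.
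\end{proof}

\subsection{Moving a witness}
\begin{proof}[Proof of Proposition \ref{generic}]
By (\ref{insert}), for a suitable $S$ there is a legal word $y$ with $H\Vdash\psi(\iota x,y)$. The induction hypothesis gives a small chart $\sD$ of $H$, containing $\iota x$ and $y$, such that $H[\sJ]\Vdash\psi(\iota x,y)$ for all $\sJ\supseteq\sD$.

\emph{Step 1: one witness for all large transverse charts.} Among the charts transverse to $\sD$ and containing $x$, choose $\sC_0$ so that the complement $B$ of Lemma \ref{split} has least rank. Choose $B$ as in part 2 of that lemma. Let $\sC\supseteq\sC_0$ be transverse to $\sD$. The free group $\langle\iota C,D\rangle$ is generated by $\iota C$, $Z_D^*$ and $B$. By minimality its rank is at least $\rk C+|Z_D^*|+\rk B$. By the Hopf property it equals $\iota C*F(Z_D^*)*B$. So $y$ defines elements $y_\sC\in H[\sC]*B$, compatible with the natural maps between these groups, and
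\begin{equation}\label{formal}
H[\sC]*B\Vdash\psi(x,y_\sC)\quad\text{for all $\sC\supseteq\sC_0$ transverse to $\sD$.}
\end{equation}

\emph{Step 2: a legal representative.} Write $y=f_1\cdots f_l$ as in Lemma \ref{split}(2) for $\sC_0$. Apply Lemma \ref{normalize} to $\iota\sC_0\vee\sD$ and $m$, obtaining $\sD^+$. Choose $\sC_1\supseteq\sC_0$ transverse to $\sD^+$, and hence to $\sD$.

Let $h\in H[\sC_1]$ be a syllable of $y_{\sC_1}$ in the free product $H[\sC_1]*B$. It is the image of some product $f_i\cdots f_j$, so it is represented by a legal word in $H[\iota\sC_1\vee\sD^+]$. By Lemma \ref{split}(3), it is represented in $H[\sC_1]$ by a legal word in $C_1*F(Z^*_{D^+})$, which is non-empty since $h\ne1$.

Take a basis of $B$ as a set of new letters, and put $H'=H*B$. Let $Z$ be the union of this basis and $Z^*_{D^+}$. Concatenating syllables, we see that $y_{\sC_1}\in H'[\sC_1]$ is represented by a legal word $w\in C_1*F(Z)$. The set $Z$ is bounded and contains no old letter.

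\emph{Step 3: the second generic chart.} Define $\iota'$ from $\sK'$, using a new set of letters $S'$, and put $H''=H'*F(S')$. Extend $\iota'|_{C_1}$ to $C_1*F(Z)$ by the identity on $Z$. The word $\iota'w$ is obtained from $w$ by inserting letters of $S'$ without cancellation, so it is legal. By the induction hypothesis there is a small chart $\sD'$ of $H''$, containing $\iota'x$, $\iota'w$ and $Z$, such that $\psi(\iota'x,\iota'w)$ has the same truth value in $H''$ and in the groups of all charts containing $\sD'$.

Apply Lemma \ref{transverse} to the chart generated by $\sD$ and $\sD'$, to get $\sC_2\supseteq\sC_1$ transverse to both. By Lemma \ref{split}(1),
$$H''[\iota'\sC_2\vee\sD']=H''[\sC_2]*B'=(H[\sC_2]*B)*F(S')*B'$$
with $B'$ free. Under this identification $(\iota'x,\iota'w)$ is $(x,y_{\sC_2})$. By (\ref{formal}), $H''\Vdash\psi(\iota'x,\iota'w)$, and (\ref{insert}) gives $G[\sK']\Vdash\varphi(x)$.
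\end{proof}
This completes the proof of Theorem \ref{core}.

\section{Normal forms from projections}
\subsection{Standard paths}
Let $\Gamma$ have no element of order two. A \emph{projection system} with constant $\theta>0$ is a family of disjoint metric spaces, called members, which $\Gamma$ permutes isometrically. The members are the points $\{g\}$, $g\in\Gamma$, and some \emph{lines} isometric to $\mathbb R$. The stabilizer of a line $Y$ is generated by an element $r_Y$ which translates it by $1$. For distinct members $X,Y$ a point $\pi_Y(X)\in Y$ is given equivariantly. Writing $d_Y(X,X')=d(\pi_Y(X),\pi_Y(X'))$, we require:
\begin{enumerate}
\item[(P1)] if $d_Y(X,X')>\theta$, then $\pi_X(Y)=\pi_X(X')$;
\item[(P2)] for given $X,X'$, only finitely many $Y$ satisfy $d_Y(X,X')>\theta$.
\end{enumerate}

\begin{lemma}\label{proj}
Let $R$ satisfy $C'(\lambda)$, with $\lambda$ below an absolute constant. Take as lines the translates $gY_r$, indexed by the cosets $g\langle r\rangle$ and parametrized with period $1$. They form a projection system with $\theta=O(\lambda)$. Its projections are within $\theta$ of nearest point projections, where $\{g\}$ is placed at $go$.
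\end{lemma}
\begin{proof}
This is the usual verification (compare \cite{BBF}), with each line rescaled separately. The lines are uniform quasi-geodesics at scale $\delta$. So if two points have projections to $Y$ more than $O(\delta)$ apart, a geodesic between them follows $Y$ between these projections, at distance $O(\delta)$. After rescaling, the projection of one member to another has diameter $O(\lambda)$.

Suppose that the projections of $X,X'$ to $Y$ are further apart than a large multiple of $\lambda$. A shortest geodesic from a point of $X'$ to $X$ passes near $Y$, so the projections of $Y$ and $X'$ to $X$ are $O(\lambda)$-close. Also, all such lines $Y$ follow one fixed geodesic from $X$ to $X'$, along segments of length at least $\delta$. By $C'(\lambda)$, two of these segments overlap in less than a third of either. So there are finitely many.

These are the axioms of \cite[Section 4]{BBFS}. By \cite[Theorem 4.1 and Lemma 4.13]{BBFS}, the projections can be moved equivariantly by $O(\lambda)$ to bounded sets satisfying (P1) and (P2). Replace each such set by the midpoint of its convex hull.
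\end{proof}

Fix a projection system and put $\epsilon=3\theta$. The union $V$ of the members is a free $\Gamma$-set. For $v\in X$ put $\pi_X(v)=v$, and $\pi_Y(v)=\pi_Y(X)$ for $Y\ne X$. This defines $d_Y$ on $V$. Let $d_\infty=\sup_Yd_Y$.

A \emph{slide} is an edge between two distinct points of a line; we also view it as a segment. A \emph{jump} is an edge from $\pi_X(X')$ to $\pi_{X'}(X)$, where $X\ne X'$ and $d_Y(X,X')\le\epsilon$ for all other $Y$. A path is \emph{standard} if it has no two consecutive slides and any two successive jumps are separated by a slide of length greater than $\epsilon$.

\begin{lemma}\label{paths}
Any $v,v'\in V$ are joined by a unique standard path $[v,v']$. If it meets $Y$, it enters at $\pi_Y(v)$ and leaves at $\pi_Y(v')$; otherwise $d_Y(v,v')\le\epsilon$. Each of its vertices projects to $\pi_Y(v)$ or $\pi_Y(v')$. In a triangle of standard paths, each side consists of an initial and a final part shared with the other sides, and of at most three jumps and four segments of length at most $2\epsilon$.
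\end{lemma}
\begin{proof}
Suppose $d_Y(X,X')>\epsilon$. For any other member $W$, one of $d_Y(X,W)$ and $d_Y(W,X')$ exceeds $\theta$. So (P1) gives $\pi_W(Y)\in\{\pi_W(X),\pi_W(X')\}$, as well as $\pi_X(Y)=\pi_X(X')$ and $\pi_{X'}(Y)=\pi_{X'}(X)$. Splitting at $Y$, existence follows by induction on the number of such $Y$. The description of the projections, and hence uniqueness, follows in the same way by induction on the number of jumps.

In particular, two standard paths from $v$ which meet the same member coincide until they enter it. If all three sides of a triangle meet one member, the triangle is a tripod. In general, the members met by one side are met by another side, with at most two exceptions, which are consecutive \cite[Lemma 3.6]{BBFS}. On a member met by just two sides, the unshared part of a slide has length at most $\epsilon$. On a member met by just one side, the slide has length at most $2\epsilon$.
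\end{proof}

Choose representatives for the $\Gamma$-orbits in $V$, including $1\in\Gamma$. Take a free generator $t_p$ for each representative $p\ne1$, and put $t_1=1$. Let $U=\Gamma*F(\{t_p\})$. An edge from $gp$ to $g'p'$ has the \emph{value} $t_p^{-1}g^{-1}g't_{p'}\in U$. Take as letters the orbits of oriented edges. No letter is its own inverse, since $\Gamma$ has no element of order two. Every word splits into maximal subwords which are read along paths. Call it legal if all these paths are standard.

This is a $\kappa$-normal form on $U$, for an absolute $\kappa$. Indeed, $U$ is the universal group of the groupoid $(V\times V)/\Gamma$. Each of its elements is thus uniquely a product of non-trivial groupoid elements in which no two neighbours are composable \cite{Hig}. Now Lemma \ref{paths} gives (N1) and (N3), and (N2) is clear. The legal form of $g\in\Gamma$ is $[1,g]$.

We need one variant. Mark a $\Gamma$-invariant set of points on the lines, at mutual distances at least $2\epsilon$, and subdivide all slides at these points. With the orbits of the resulting edges as letters, we get the \emph{marked} normal form on $U$. It also has an absolute constant $\kappa$. For (N2), a slide made of three or more letters is longer than $\epsilon$. For (N3), a segment of length $2\epsilon$ in a slide meets at most three of its letters.

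\subsection{The quotient}
Let $\Pi$ be the subgroup generated by all the $r_Y$. Put $\bar\Gamma=\Gamma/\Pi$, $\bar V=V/\Pi$ and $\bar U=\bar\Gamma*F(\{t_p\})$. As letters for $\bar U$ take the orbits of jumps, and of pairs of distinct points on the circles $Y/\langle r_Y\rangle$. We again call the latter slides, and measure their length along the shorter arc. Legal paths and words are defined by the same rules as before. If $d_\infty(v,v')<1-\epsilon$, then the image of $[v,v']$ is legal. Every legal path lifts to a standard path with all slides of length at most $1/2$.

\begin{prop}\label{quotient}
If $\epsilon\le1/100$, this is a $\kappa$-normal form on $\bar U$ for an absolute $\kappa$.
\end{prop}
\begin{proof}
Property (N2) is clear, and it suffices to check (N1) and (N3) for paths. For (N1) we use van der Waerden's method. Fix $z\in V$, and let $\Omega$ be the set of words read along legal paths starting at $\bar z$. For $d_\infty(z,v)\le0.9$, let $w(v)\in\Omega$ be the image of $[z,v]$. Define
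$$w(v)\cdot(v,u)=w(u)\qquad\text{if }d_\infty(z,v)\le0.6\text{ and }d_\infty(v,u)\le0.1.$$
This depends only on $w(v)$ and on the orbit of $(v,u)$. Indeed, two such lifts of $w(v)$ differ by a sequence of moves. Each move replaces a slide on a line $Y$ by the complementary one, both of length at least $0.4$, and applies $r=r_Y^{\pm1}$ to the rest of the path. Both $[z,u]$ and $[z,ru]$ then meet $Y$, so by Lemma \ref{paths} they have the same image.

Choosing a lift with $d_\infty(z,v)\le1/2$, we see that $(w\cdot(v,u))\cdot(u,u')=w\cdot(v,u')$ when $v,u,u'$ are pairwise $0.1$-close. Cut slides into steps of length at most $\epsilon$. Then every path in $V$ acts on those words of $\Omega$ which end at the orbit of its origin, and loops of diameter at most $0.1$ act trivially. A slide acts by adding itself, modulo $1$, to the final slide of the word (possibly empty).

We claim that every loop acts trivially. It is enough to consider the loops $[v_0,v]\,(v,u)\,[u,v_0]$ with $d_\infty(v,u)\le\epsilon$. If $[v_0,v]$ has slides longer than $2\epsilon$, let $Y$ carry the last one. Then $[v_0,u]$ also meets $Y$, and the two paths agree until they enter it. So we may replace $v_0$ by $\pi_Y(v)$. Now $d_\infty(v_0,v)\le2\epsilon$, and by Lemma \ref{paths} the loop has diameter at most $6\epsilon$. This proves the claim.

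Let $\nu(v)$ be the result of applying any path from $z$ to $v$ to the empty word. It is a legal path from $\bar z$ to $\bar v$. We have $\nu(r_Yv)=\nu(v)$: choose a path through $Y$ and insert a slide of length $1$, which acts trivially. So $\nu(v)$ depends only on $\bar v$. Finally, a word of $\Omega$ equals $\nu(v)$, where $v$ is the endpoint of a lift with slides of length at most $1/2$. This proves (N1).

For (N3), take two legal paths with the same origin and remove their common initial letters. Lift them to $[v,v']$ and $[v,v'']$ with slides of length at most $1/2$, and let $X$ be the member containing $v$. If $X$ is a line, apply a power of $r_X$ to $v''$, if necessary, so that $d_X(v',v'')\le1/2$. The lifts have no other member in common, since their first letters differ. Hence $d_\infty(v',v'')\le1/2+\epsilon$, and $[v',v'']$ has a legal image. So the triangle is the image of a standard triangle, and (N3) follows from Lemma \ref{paths}.
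\end{proof}

\section{Transfer of formulas}
\subsection{Proof of Theorem \ref{stable}}
In this subsection $U$ and $\bar U$ may be enlarged by any common set of free letters. Call a tuple in $U$ \emph{$(\tau,\eta)$-clean} if one can choose on each line $Y$, $\Gamma$-invariantly, an $r_Y$-orbit $I_Y$ of open intervals of length $\eta$ with the following property: in the unmarked legal forms of the entries, every slide which meets $I_Y$ has length at most $\tau$.

\begin{prop}\label{game}
For every formula $\varphi$ there is an integer $c(\varphi)\ge100$ with the following property. If $\epsilon\le\tau$ and $c(\varphi)\tau\le\eta\le1/2$, and $x$ is $(\tau,\eta)$-clean, then $U\Vdash\varphi(x)$ if and only if $\bar U\Vdash\varphi(\bar x)$.
\end{prop}
\begin{proof}
We argue by induction on $\varphi$. For the atomic formula, suppose that $u=x_1x_2x_3^{-1}\ne1$. Each maximal path in the legal form of $u$ has the same endpoints as a composite of at most three maximal paths of the $x_i^{\pm1}$. Projecting to a line $Y$, we see that a slide of $u$ is covered by three segments, each of which misses $I_Y$ or has length at most $\tau$. So the slide has length at most $1-\eta+3\tau<1-\epsilon$. The image of the legal form of $u$ is therefore legal and non-empty, and $\bar u\ne1$. The other implication and the Boolean steps are clear.

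Let $\varphi=\exists y\,\psi(x,y)$, and let $N$ be given by Theorem \ref{core} for $\psi$. Put $n=2c(\psi)+2$ and $c(\varphi)=2n(N+1)+2$.

Suppose $U\Vdash\psi(x,y)$. In each interval of each $I_Y$, mark invariantly the endpoints of $n(N+1)$ consecutive steps of length $2\tau$. These steps are letters of the marked normal form, and they do not occur in $x$. Let $E$ be the set given by Theorem \ref{core} for $(x,y)$. For each orbit of lines choose $n$ consecutive steps outside $E$, and let $T$ consist of all the chosen steps. By (\ref{replace}), $\psi(x,\mu_Ty)$ holds in $U*F(T)$. No slide of $\mu_Ty$ contains a chosen step. So a slide which meets the interior of the union of the middle $n-2$ chosen steps has length at most $4\tau$. Thus $(x,\mu_Ty)$ is $(4\tau,4\tau c(\psi))$-clean, and by induction $\bar U\Vdash\varphi(\bar x)$.

Conversely, suppose $\bar U\Vdash\psi(\bar x,\bar y)$, and let $E$ be the corresponding set for the normal form of Proposition \ref{quotient}. Let $T$ consist of the slides outside $E$ which have length greater than $\tau$ and an endpoint in some $I_Y$. The legal form of $\bar x$ is the image of that of $x$, so it has no letter in $T$. By (\ref{replace}), $\psi(\bar x,\mu_T\bar y)$ holds. Choose invariantly $I'_Y\subseteq I_Y$, with intervals of length $\eta/(2N+1)$, containing no endpoint of a slide in $E$. Lift the slides of $\mu_T\bar y$ of length at most $\tau$ to the shorter arc. The others have no endpoint in $I'_Y$; lift each to the arc that misses $I'_Y$. This gives a legal word $y'$ for $U*F(T)$ with image $\mu_T\bar y$, and $(x,y')$ is $(\tau,\eta/(2N+1))$-clean. Since $c(\varphi)\ge(2N+1)c(\psi)$, induction gives $U\Vdash\varphi(x)$.
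\end{proof}

Under the hypotheses of Theorem \ref{stable}, use the projection system of Lemma \ref{proj}. Both $\epsilon$ and the distances $d_\infty(1,a_i)$ are $O(\lambda)$. So $a$ is $(\tau,1/2)$-clean for some $\tau=O(\lambda)$ with $\tau\ge\epsilon$. For $\lambda$ small in terms of $\varphi$, Proposition \ref{game} applies. Since $U$ and $\bar U$ differ from $\Gamma$ and $\bar\Gamma$ by a free factor which is a free group, Theorem \ref{stable} follows. \qed

\subsection{Proof of Theorem \ref{ah}}
For a suitable acylindrical action on a hyperbolic space, $G$ has a loxodromic element $h$ whose maximal elementary subgroup is $\langle h\rangle$ (\cite[Section 6]{DGO}, \cite{Osin}). Distinct translates of its quasi-axis $Y$ have uniformly bounded projections. As in Lemma \ref{proj}, they give a projection system for some $\theta$, and hence a normal form on a group $U=G*F(\{t_p\})$.

Fix $g\notin\langle h\rangle$ and consider $w=h^{m_1}g\cdots h^{m_k}g$ with all $m_i$ large. Its legal form consists of translates of three fixed paths (from $1$ to $Y$, from $Y$ to $gY$, and from $Y$ to $g$), joined by slides of lengths $m_i+O(1)$. So for any $n,k$ there are $w_1,\dots,w_n\in G$, each with $k$ \emph{private} letters, that is, letters which occur just once in the whole collection.

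We apply the Tarski--Vaught test to $G\le G*F_\omega$. Suppose that $\psi(a,y(s_1,\dots,s_n))$ holds in $G*F_\omega$, where $a$ is a tuple in $G$ and $y$ is a word in free generators $s_j$ with coefficients in $G$. By (N3), $\mu_T(uv)=\mu_T(u)\mu_T(v)$ whenever $T$ avoids a certain set of at most $3\kappa$ letters. Together with (\ref{replace}), this gives a set of letters, of size bounded independently of the $w_j$, such that for every $T$ avoiding it,
$$U\Vdash\psi(a,y(w_1,\dots,w_n))\iff U*F(T)\Vdash\psi(a,y(\mu_Tw_1,\dots,\mu_Tw_n)).$$
For $k$ large, we can let $T$ consist of one private letter $e_j$ from each $w_j$. Then $\mu_Tw_j=u_je_j^{\pm1}v_j$ with $u_j,v_j\in U$. These elements freely generate a complement to $U$, so the right-hand side is true. Hence $y(w_1,\dots,w_n)$ is a witness in $G$.

Thus $G$ is elementary in $G*F$ when $F$ has infinite rank. If $F$ has finite rank, then $G*F$ also satisfies the hypotheses. Both $G$ and $G*F$ are then elementary in $G*F*F_\omega$, and the result follows. \qed

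\subsection{Proof of Theorem \ref{main}}
Since $\|r\|\ge1/\lambda$, Theorem \ref{stable} applies to the constants of $\sigma$ when $\lambda$ is small. Theorem \ref{ah} applies to $\Gamma$. It remains to prove the following.

\begin{lemma}\label{quotah}
Let $\Gamma$ be as in Theorem \ref{main}. If $\lambda$ is below an absolute constant, then $\bar\Gamma$ satisfies the hypotheses of Theorem \ref{ah}.
\end{lemma}
\begin{proof}
We may assume $R\ne\emptyset$. The group $\bar\Gamma$ acts on the graph of jumps and slides with vertex set $\bar V$, freely on vertices and without inversions. An element of order two would reverse a legal path, so there is none. By (N3), legal paths are uniform quasi-geodesics and form thin triangles. So the graph is hyperbolic \cite[Proposition 3.1]{Bow}.

By (N3) again, an element which moves both ends of a long legal path a bounded distance shifts the middle of the path along itself by a bounded amount. This shift determines the element. Hence the action is acylindrical, as in \cite{BBFS}.

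Orbits are unbounded. Take a line $Y$ which passes through $1$ in the Cayley graph, and a vertex $g$ on it about a quarter of a period from $1$. The distinct lines $Y$ and $gY$ both pass through $g$, so all slides on the standard path between them have length $O(\lambda)$. Also $d_Y(g^{-1}Y,gY)=1/4+O(\lambda)$. So the $\langle g\rangle$-translates of this path, joined by slides on the lines $g^iY$, form a $g$-periodic standard path with legal image.

An element of a finite normal subgroup moves all points of an orbit a bounded distance. It therefore shifts arbitrarily long legal paths by a bounded amount. Having finite order, it is trivial. Finally, $\bar\Gamma$ is non-abelian, by Theorem \ref{stable} applied to two non-commuting generators. An infinite virtually cyclic group with no element of order two and no non-trivial finite normal subgroup is cyclic. So $\bar\Gamma$ is not virtually cyclic, and it is acylindrically hyperbolic by \cite[Theorem 1.1]{Osin}.
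\end{proof}

\section{Appendix: Random relators}
Theorem \ref{random} follows from Theorems \ref{stable} and \ref{ah}, Lemma \ref{quotah}, and the next lemma. The lemma is a standard estimate; compare \cite[Section 6]{CFH} for boundedly many relators.

\begin{lemma}
Let $0<\lambda<1/2$ and $d=\lambda/1000$. Let $R$ be chosen as in Theorem \ref{random}, with at most $|B_\ell|^d$ elements. Outside an event of exponentially small probability, $R$ satisfies $C'(\lambda)$ and $\|r\|\ge\ell/3$ for all $r\in R$.
\end{lemma}
\begin{proof}
Implicit constants depend on $\Gamma$ and its generators. Balls and spheres of radius $n$ have size comparable to $e^{\alpha n}$, for some $\alpha>0$ \cite{Coo}. Fix a geodesic word for each element of $\Gamma$, and put $m=\lfloor\lambda\ell/200\rfloor$. A \emph{repetition} is a pair of subwords $u,u'$, in different relators or at disjoint positions of one relator, such that $|u'|\ge m$ and $u'=bu^{\pm1}b'$ in $\Gamma$ with $|b|,|b'|=O(1)$.

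Once the positions, the sign and $b,b'$ are fixed, $u'$ is determined by $u$. Counting the possibilities for the remaining subwords gives probability $O(e^{-\alpha m})$. So a repetition exists with probability $O(\ell^4e^{\alpha(2d\ell-m)})$. Some relator is shorter than $\ell/2$ with probability $O(e^{\alpha(d-1/2)\ell})$. Both are exponentially small. Assume that neither event occurs and that $\ell$ is large.

The geodesics from $1$ to $r$ and to $r^{-1}$ fellow-travel for at most $m+O(1)$. So $\|r\|\ge\ell/3$, and each period of $Y_r$ follows a translate of a middle subword of $r$. If $C'(\lambda)$ fails for $r,r',g$, then $Y_r$ and $gY_{r'}$ fellow-travel for length $60m$. A part of length $19m$ lies in a single period of each. This gives a repetition if $r\ne r'$. It also gives one if $r=r'$ and the matching of the two subwords reverses direction or shifts positions by at least $2m$.

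In the remaining case some $g'\in\langle r\rangle g\langle r\rangle$ moves each point of a subword of length $19m$ by at most $2m+O(1)$. As $g\notin\langle r\rangle$, the element $g'$ is non-trivial, hence loxodromic. Apart from $m+O(1)$ at each end, the subword follows its axis. A power of $g'$ with translation length between $2m$ and $5m$ then gives a repetition, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} S. Andr\'e, J. Fruchter, Formal solutions and the first-order theory of acylindrically hyperbolic groups, J. London Math. Soc. 105 (2022).
\bibitem{BBF} M. Bestvina, K. Bromberg, K. Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups, Publ. Math. IH\'ES 122 (2015).
\bibitem{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara, A. Sisto, Acylindrical actions on projection complexes, Enseign. Math. 65 (2019); arXiv:1711.08722.
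\bibitem{Bow} B. Bowditch, Uniform hyperbolicity of the curve graphs, Pacific J. Math. 269 (2014).
\bibitem{Coo} M. Coornaert, Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov, Pacific J. Math. 159 (1993).
\bibitem{CFH} R. Coulon, F. Fournier-Facio, M.-C. Ho, First-order theory of torsion-free Tarski monsters, arXiv:2508.21244.
\bibitem{DGO} F. Dahmani, V. Guirardel, D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, Mem. Amer. Math. Soc. 245 (2017).
\bibitem{Hig} P. J. Higgins, Notes on categories and groupoids, Van Nostrand Reinhold, 1971.
\bibitem{JZ} A. Jaikin-Zapirain, Free groups are $L^2$-subgroup rigid, arXiv:2403.09515.
\bibitem{KMS} O. Kharlampovich, A. Miasnikov, R. Sklinos, First-order sentences in random groups III, arXiv:2507.19740.
\bibitem{KM} O. Kharlampovich, A. Myasnikov, Elementary theory of free non-abelian groups, J. Algebra 302 (2006).
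\bibitem{KS1} O. Kharlampovich, R. Sklinos, First-order sentences in random groups I: universal sentences, arXiv:2106.05461.
\bibitem{KS2} O. Kharlampovich, R. Sklinos, First-order sentences in random groups II: $\forall\exists$-sentences, arXiv:2212.11780.
\bibitem{Lew} J. Lewin, Fields of fractions for group algebras of free groups, Trans. Amer. Math. Soc. 192 (1974).
\bibitem{M1} S. Massalha, Sentences over random groups I: existential sentences, arXiv:2406.15080.
\bibitem{M2} S. Massalha, Sentences over random groups II: sentences of minimal rank, arXiv:2406.15089.
\bibitem{Mer} Yu. I. Merzlyakov, Positive formulae on free groups, Algebra i Logika 5 (1966).
\bibitem{Osin} D. Osin, Acylindrically hyperbolic groups, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{RS} E. Rips, Z. Sela, Canonical representatives and equations in hyperbolic groups, Invent. Math. 120 (1995).
\bibitem{S3} Z. Sela, Diophantine geometry over groups III: rigid and solid solutions, Israel J. Math. 147 (2005).
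\bibitem{S6} Z. Sela, Diophantine geometry over groups VI: the elementary theory of a free group, Geom. Funct. Anal. 16 (2006).
\bibitem{S7} Z. Sela, Diophantine geometry over groups VII: the elementary theory of a hyperbolic group, Proc. London Math. Soc. 99 (2009).
\end{thebibliography}
\end{document}
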